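\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defi}[subsubsection]{Definition}
\newcommand{\Qr}{{\bf Q}}
\newcommand{\Ne}{{\bf N}}
\newcommand{\Ze}{{\bf Z}}
\newcommand{\DD}{{\cal D}}
\newcommand{\GG}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\MM}{{\cal M}}
\newcommand{\NN}{{\cal N}}
\newcommand{\OO}{{\cal O}}
\newcommand{\PP}{{\cal P}}
\newcommand{\UU}{{\cal U}}
\newcommand{\XX}{{\cal X}}
\newcommand{\YY}{{\cal Y}}
\newcommand{\Dc}[1]{\widehat{\DD}^{(#1)}}
\newcommand{\Ddag}{\DD^{\dagger}}
\newcommand{\der}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
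\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\DR}{DR}
\begin{document}
\title{Holonomic arithmetic $\DD$-modules\\ without Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\selectlanguage{english}
\begin{abstract}
Let $V$ be a complete discrete valuation ring of mixed characteristic with perfect residue field, and $\XX$ a smooth formal $V$-scheme. We study holonomic modules over Berthelot's sheaf $\Ddag_{\XX,\Qr}$, in any dimension and without Frobenius structure. We show that their characteristic cycles become constant as the level grows, that they have finite length, and that holonomicity is preserved by proper direct images and by non-characteristic inverse images. The characteristic variety of a non-holonomic module may oscillate with the level, which disproves a conjecture of Abe. We deduce a finite length theorem over the arithmetic distribution algebra of a reductive group.
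\end{abstract}
\selectlanguage{french}
\begin{abstract}
Nous étudions les $\Ddag$-modules holonomes en toute dimension, sans structure de Frobenius. Leurs cycles caractéristiques se stabilisent quand le niveau croît, ils sont de longueur finie, et l'holonomie est préservée par image directe propre et par image inverse non caractéristique. Un exemple non holonome infirme une conjecture d'Abe. Nous en déduisons un théorème de longueur finie sur l'algèbre de distributions arithmétiques d'un groupe réductif.
\end{abstract}
\selectlanguage{english}
{\let\thefootnote\relax\footnotetext{MSC classification 2020: 14F10, 14F30, 16S32, 22E50}}
\tableofcontents

\section{Introduction}

Let $p$ be a prime number, $V$ a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field, and $\XX$ a smooth formal $V$-scheme. In characteristic zero, a holonomic $\DD$-module has a characteristic cycle, it has finite length, and its proper direct images are holonomic. For $\Ddag_{\XX,\Qr}$-modules endowed with a Frobenius structure, Berthelot established the first two properties and conjectured the third \cite[\S 5]{Be3}. The Frobenius structure serves to bring the module down to a fixed level. A general coherent module has instead one characteristic variety for each large level $m$, and their behaviour as $m$ grows was understood only on curves. In this article we prove the three properties in every dimension, with no Frobenius structure.

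\vskip5pt
One reason for wanting such a theory comes from representation theory. Huyghe and Schmidt \cite{HS1} attach to a smooth affine group $G$ an arithmetic distribution algebra $D^{\dagger}(\GG)_{\Qr}$, whose modules describe rigid analytic representations. For reductive $G$, they localize these modules on the flag variety \cite{HS2}. Nothing in the definition of a representation provides a Frobenius structure on its localization.

\vskip5pt
Our method is to join the levels $m$ and $m+1$ by a one-parameter family of filtrations. The associated graded module changes at finitely many values of the parameter. At each of them, the cone at infinity of a certain cycle is replaced by its tangent cone along the zero section. The multiplicity of a variety at a point is smaller than its degree unless the variety is a cone, so a well-ordered invariant decreases whenever the cycle changes. For direct images, we raise the level only along the fibres. This leaves the direct image unchanged, and it eventually removes the part of the support which is too large over the base.

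\vskip5pt
The article is organized as follows. Section~\ref{s-rappels} recalls the characteristic cycle $\CC^{(m)}$ of level $m$. Section~\ref{s-level} compares two consecutive levels, for operators with coefficients in an auxiliary algebra.

In section~\ref{s-hol} we deduce the stability of the cycle. Below, $\NN$ is a model of $\MM$ at some finite level, and $\NN_m$ is its extension to level $m$.\\
\noindent{\bf Theorem} \ref{stability}, {\bf Corollary} \ref{length}. {\it Let $\MM$ be a holonomic $\Ddag_{\XX,\Qr}$-module. The cycle $\CC^{(m)}(\NN_m)$ is independent of $m$ for large $m$. The resulting cycle $\CC(\MM)$ is additive, is nonzero if $\MM\neq0$, and equals Berthelot's cycle when $\MM$ has a Frobenius structure. The module $\MM$ has finite length.}

The characteristic varieties then stabilize as well (\ref{purity}). Abe \cite{Ab} formulated a conjecture which implies their stabilization for all coherent modules. In this generality the conjecture is false.\\
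\noindent{\bf Proposition} \ref{counter}. {\it On $\widehat{\bf G}_{\rm m}^3$ there is a cyclic module $\NN$ such that $\Car^{(m)}(\NN_m)$ contains a given hypersurface if and only if $m$ is odd.}

Section~\ref{s-op} treats the cohomological operations. Its main result is the direct image part of Berthelot's conjectures \cite[5.3.6]{Be3}, freed from the Frobenius hypothesis.\\
\noindent{\bf Theorem} \ref{direct}. {\it Let $f\colon\XX\to\YY$ be a proper morphism of smooth formal schemes. If $\MM$ is a holonomic $\Ddag_{\XX,\Qr}$-module, then all the $\HH^if_+\MM$ are holonomic.}\\
We also compute the cycle of $f_+\MM$, obtain the index formula, and treat non-characteristic inverse images (\ref{inverse}). Stability under all operations cannot be expected, because of Liouville exponents; see \cite{Ca3}.

In section~\ref{s-dist} we return to the distribution algebra of a split reductive group.\\
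\noindent{\bf Corollary} \ref{dist}. {\it Let $M$ be a finitely generated $U(\mathfrak g)$-module with trivial infinitesimal character and holonomic Beilinson--Bernstein localization. Then $D^{\dagger}(\GG)_{\Qr}\ot_{U(\mathfrak g)}M$ has finite length.}

\vskip5pt
On curves, stability and finite length are due to Abe \cite{Ab} and Abe--Marmora \cite[\S1]{AM}, who use microdifferential operators; finite length at level $0$ goes back to Garnier \cite{Ga}. We do not address here the microlocal description of the characteristic variety which Abe's conjecture predicts for holonomic modules. Caro \cite{Ca1} introduced holonomicity without Frobenius structure, and extended to it Bernstein's inequality and Virrion's homological criterion \cite{Vi}; see also \cite{AW} for Bernstein's inequality at level $0$. We recover these two statements along the way. In the presence of a Frobenius structure, Caro proved the purity of the characteristic variety \cite{Ca4} and, on projective formal schemes, Berthelot's conjectures \cite{Ca2}. The latter proof rests, through \cite{CT}, on Kedlaya's semistable reduction theorem for $F$-isocrystals, which is not used here. The modules $D^{\dagger}(\GG)_{\Qr}\ot M$ for $M$ in the principal block of category $\OO$ are studied in \cite{HS3}.

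Several of our tools have antecedents elsewhere. The variation of leading terms with a weight is the idea behind the Gröbner fan \cite{MR,ACG}. The lexicographic invariant is of the same kind as Massey's Lê numbers \cite{Ma}. The support over the centre in characteristic $p$ is the arithmetic support of \cite{Ko}.

\vskip5pt
{\it Notations:} $\pi$ is a uniformizer of $V$, $k$ is the residue field, $K$ is the fraction field, and $e$ is the absolute ramification index. Formal schemes are smooth, separated, quasi-compact and of pure dimension over $V$. The special fibre of $\XX$ is $X$, and $n=\dim X$. A bar denotes reduction modulo $\pi$, and an index $\Qr$ denotes tensor product with $\Qr$. A finite module is a finitely generated one. If $W$ is a coherent sheaf whose support has dimension $\le d$, then $[W]_d$ is its $d$-dimensional cycle. The empty set has dimension $-\infty$.

\section{Recollections on arithmetic differential operators}\label{s-rappels}

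\subsection{Models and lattices}

The following facts are in \cite[\S3]{Be1}. The sheaf $\Dc{m}_{\XX}$ is coherent. On an affine open its sections form a noetherian ring, and coherent modules correspond to finite modules and have no higher cohomology. Every coherent $\Dc{m}_{\XX,\Qr}$-module $\NN$ has a {\it lattice}, that is, a coherent $\Dc{m}_{\XX}$-submodule $\NN^{\circ}$ with $\NN^{\circ}_{\Qr}=\NN$. We write $\bar\NN=\NN^{\circ}/\pi\NN^{\circ}$.

The maps $\Dc{m}_{\XX,\Qr}\to\Dc{m+1}_{\XX,\Qr}$ are flat, and $\Ddag_{\XX,\Qr}$ is their inductive limit. Every coherent $\Ddag_{\XX,\Qr}$-module $\MM$ has a {\it model}, that is, a coherent $\Dc{m_0}_{\XX,\Qr}$-module $\NN$ with $\Ddag_{\XX,\Qr}\ot\NN\simeq\MM$. We put $\NN_m=\Dc{m}_{\XX,\Qr}\ot\NN$ for $m\ge m_0$. Morphisms and exact sequences descend to all large levels. In particular two models become isomorphic, and $\MM=0$ if and only if $\NN_m=0$ for large $m$.

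\subsection{Local description}\label{local}

A {\it chart} is an affine formal scheme $\XX=\Spf A$ with étale coordinates $t_1,\dots,t_n$. Fix $m$, and put
$$q=p^m,\qquad Q=p^{m+1},\qquad \eta_i=\der_i^{[q]},\qquad \zeta_i=\eta_i^p,\qquad \eta_i'=\der_i^{[Q]},$$
where $\der_i^{[j]}=\der_i^j/j!$. The operators of level $m$ have as $A$-basis the products of the elements $\der_i^{\langle j\rangle}=\lfloor j/q\rfloor!\,\der_i^{[j]}$. Comparing valuations of factorials, one finds that $\zeta_i=pu\,\eta'_i$ for some $u\in\Ze_{(p)}^{\times}$, and that each of the two families
$$\der^{[\beta]}\eta^{\gamma}\quad(\beta_i<q,\ \gamma\in\Ne^n),\qquad\qquad \der^{[\beta]}\zeta^{\gamma}\quad(\beta_i<Q,\ \gamma\in\Ne^n)$$
is also an $A$-basis. Let $\widehat D^{(m)}=\Gamma(\XX,\Dc{m}_{\XX})$. Leibniz's formula gives
\begin{equation}\label{comm}
[\eta'_i,\widehat D^{(m)}]\subset\widehat D^{(m)},\qquad [\zeta_i,\widehat D^{(m)}]\subset p\,\widehat D^{(m)}.
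\end{equation}

Let $\bar A^q\subset\bar A$ be the subring of $q$-th powers. In the reduction $\bar D^{(m)}$ of $\widehat D^{(m)}$, the submodule $\Lambda_m=\bigoplus_{\beta_i<q}\bar A\der^{[\beta]}$ is a subring. It is isomorphic to ${\rm End}_{\bar A^q}(\bar A)$, a matrix ring of size $q^n$ over $\bar A^q$, and $[\eta_i,\Lambda_m]\subset\Lambda_m$. We filter $\bar D^{(m)}$ by the degree in $\eta$, with $\Lambda_m$ in degree $0$. The graded ring is then the polynomial ring $\Lambda_m[\eta]$, with $\eta$ central. Finally, $\bar D^{(m)}$ is an Azumaya algebra over its centre $\bar A^Q[\zeta]$ \cite{GLQ}.

\subsection{Characteristic cycles of level $m$}\label{cycles}

Let $F$ be the absolute Frobenius of $X$. By Frobenius descent \cite[2.3.6]{Be2}, a coherent $\DD^{(m)}_X$-module $E$ is of the form $F^{m*}E_0$, for a unique coherent $\DD^{(0)}_X$-module $E_0$. This takes place on the special fibre, and requires no lifting of $F$. Choose a good filtration on $E_0$. We let $\Car(E)\subset T^*X$ be the support of $\gr E_0$, and put $\CC_d(E)=[\gr E_0]_d$ if $\dim\Car(E)\le d$. If $\Car(E)$ lies in a closed set $C$, we write $[E]$ for the class of $\gr E_0$ in the Grothendieck group $K_0'(C)$ of coherent sheaves supported on $C$. These invariants are independent of the filtration and additive in exact sequences.

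For a coherent $\Dc{m}_{\XX,\Qr}$-module $\NN$, the invariants of $\bar\NN$ do not depend on the lattice \cite[\S\S5.2, 5.4]{Be3}. We denote them by $\Car^{(m)}(\NN)$, $\CC_d^{(m)}(\NN)$ and $[\NN]$. We put $\CC^{(m)}=\CC^{(m)}_n$ and $\dim\NN=\dim\Car^{(m)}(\NN)$. For a coherent $\Dc{m}_{\XX}$-module $\HH$, the kernel $\HH[\pi]$ of $\pi$ has its variety inside that of $\HH/\pi\HH$, and
\begin{equation}\label{torsion}
[\HH_{\Qr}]=[\HH/\pi\HH]-[\HH[\pi]].
\end{equation}
Consequently, for a bounded complex with coherent cohomology, the alternating sum of the classes of the cohomology modules is the same after inverting $p$ as after derived reduction modulo $\pi$.

On a chart, identify $\Spec\bar A^q[\eta]$ with $T^*X=\Spec\bar A[\xi]$ by $a\mapsto a^q$, $\xi_i\mapsto\eta_i$. On $E=\bar A\ot_{F^m}E_0$, the operator $\der_i^{[j]}$ kills $1\ot x$ for $0<j<q$, and $\eta_i(1\ot x)=1\ot\der_ix$ \cite[2.2.4]{Be2}. A good filtration of $E_0$ therefore induces one of $E$, for which $\gr E$ is a sum of $q^n$ copies of $\gr E_0$ over $\bar A^q[\eta]$. Thus, for any good filtration of $E$, the support of $\gr E$ is $\Car(E)$ and
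\begin{equation}\label{morita}
[\gr E]_d=q^n\,\CC_d(E).
\end{equation}

\begin{defi}
A coherent $\Ddag_{\XX,\Qr}$-module is holonomic if it has a model $\NN$ with $\dim\NN\le n$.
\end{defi}

This agrees with the definitions of Berthelot and Caro, by the homological criterion recovered in~\ref{purity}.

\section{Change of level}\label{s-level}

\subsection{Two degenerations of a cycle}\label{degen}

Let $\fc$ be a commutative noetherian ring, and $W$ a finite module over $\fc[\zeta]=\fc[\zeta_1,\dots,\zeta_n]$. We denote by $W_{\infty}$ the graded module of a good increasing filtration of $W$, where $\deg\zeta_i=1$. We denote by $W_0$ the graded module of the $(\zeta)$-adic filtration. Suppose that $W=H[\zeta]/J$, with $H$ finite over $\fc$. Then one may take for $W_{\infty}$ the quotient of $H[\zeta]$ by the highest forms of the elements of $J$, and $W_0$ is the quotient by their lowest forms. An element of $\fc$ is nilpotent on $W$ if and only if it is nilpotent on $W_{\infty}$, and it is then nilpotent on $W_0$.

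Assume now that $\fc$ is of finite type over a field. Then $\dim W_0\le\dim W=\dim W_{\infty}$. If $\dim W\le d$, the cycles $[W_{\infty}]_d$ and $[W_0]_d$ depend only on $[W]_d$, and do so additively. They are its specializations to the cone at infinity and to the normal cone along $\zeta=0$. If the support of $W$ has pure dimension $d$, so does that of $W_\infty$.

Fix a closed embedding of $U=\Spec\fc$ in an affine space, and suppose $\dim U\le n$. Let $C\subset U\times{\bf A}^n$ be irreducible, closed and conical. Let $Y\subset U$ be its image, of dimension $i$ and with generic point $y$. Put
$$\mu_i(C)=\deg Y\cdot\deg C_y,\qquad \mu_j(C)=0\quad(j\ne i),$$
where degrees are those of projective closures, and $C_y\subset{\bf A}^n_{k(y)}$ is the fibre. By linearity, an effective conical $d$-cycle $Z$ has an invariant
$$\mu(Z)=(\mu_n(Z),\dots,\mu_0(Z))\in\Ne^{n+1},$$
which vanishes only if $Z=0$. We order $\Ne^{n+1}$ lexicographically, and write
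$$Z'\preceq Z\quad\text{if}\quad Z'=Z\ \text{ or }\ \mu(Z')<\mu(Z).$$
This is a partial order with no infinite strictly decreasing sequence. It is compatible with sums and with multiplication by positive integers. If $Z-Z'$ is effective, then $Z'\preceq Z$.

In characteristic $p$, raising all coordinates to the $p$-th power multiplies the degree of an $i$-dimensional cycle by $p^i$. Let $\Phi\colon U\times{\bf A}^n\to U'\times{\bf A}^n$ be a morphism of this form. Applying the remark to $Y$ and to $C_y$, we get
\begin{equation}\label{frobdeg}
\mu(\Phi_*Z)=p^d\mu(Z).
\end{equation}

\begin{lem}\label{cone}
If $\dim W\le d$, then $[W_0]_d\preceq[W_{\infty}]_d$.
\end{lem}
\begin{proof}
By additivity we may assume that $W=\OO(C)$, with $C$ integral of dimension $d$. If $C$ is conical, both cycles are $[C]$. Otherwise, let $Y$ be the closure of the image of $C$ in $U$, of dimension $i$ and with generic point $y$. Both cycles lie over $Y$, so their invariants $\mu_j$ vanish for $j>i$. Their invariants $\mu_i$ are $\deg Y\cdot{\rm mult}_0C_y$ and $\deg Y\cdot\deg C_y$ respectively. The integral scheme $C_y$ is not a cone, and we must show that ${\rm mult}_0C_y<\deg C_y$.

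This is clear if $0\notin C_y$. If $0\in C_y$, then $c=\dim C_y\ge1$. Blow up the origin in the projective closure of $C_y$. If $H$ is the hyperplane class and $D$ the exceptional divisor, then $\deg C_y-{\rm mult}_0C_y=(H-D)^c$. The divisor $H-D$ defines the projection from the origin. This projection is generically finite on $C_y$, because $C_y$ is not a cone. Hence $(H-D)^c>0$.
\end{proof}

\subsection{Operators with coefficients}\label{coeff}

In the rest of this section, $\XX=\Spf A$ is a chart. Let $B$ be a $\pi$-adically complete $V$-algebra without $\pi$-torsion. We assume that $\bar B$ is a finite module over a central $k$-subalgebra $\fz$ of finite type. The two cases that we need are $B=V$, and the ring of operators of a fixed level on a second chart. Put
$$R_m=\widehat D^{(m)}\hot_VB,\qquad L=\bigoplus_{\beta_i<Q}(A\hot_VB)\,\der^{[\beta]},\qquad \fc=\bar A^Q\ot_k\fz .$$
By~\ref{local}, the elements of $R_m$ are uniquely written $\sum f_{\gamma}\zeta^{\gamma}$, and those of $R_{m+1}$ are uniquely written $\sum f_{\gamma}\eta'^{\gamma}$, with $f_{\gamma}\in L$ tending to $0$. The relations (\ref{comm}) hold in $R_m$. The ring $\bar R_m$ is finite over its central subring $\fc[\zeta]$, so $R_m$ is noetherian.

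\begin{lem}\label{flat}
The map $R_{m,\Qr}\to R_{m+1,\Qr}$ is flat and has dense image.
\end{lem}
\begin{proof}
We follow \cite[3.5.3]{Be1}. The ring $R'=R_{m,\Qr}\cap R_{m+1}$ is generated by $R_m$ and the commuting elements $\eta'_i$. By (\ref{comm}), its graded ring for the degree in $\eta'$ is a quotient of a polynomial ring over $R_m$. So $R'$ is noetherian. Moreover $R'_{\Qr}=R_{m,\Qr}$, and $R_{m+1}$ is the $\pi$-adic completion of $R'$.
\end{proof}

Let $N$ be a finite $R_{m,\Qr}$-module, and $\bar N$ the reduction of a lattice. We let $\dim N$ be the dimension of the support of $\bar N$ over $\fc[\zeta]$, and $\Sigma(N)\subset\Spec\fz$ the closed set defined by the annihilator of $\bar N$ in $\fz$. Neither depends on the lattice.

Give $\bar N$ a good filtration $({\rm Fil}_j)$ for the degree in $\eta$, with $\bar B$ in degree $0$. Then $({\rm Fil}_{pj})$ is a good filtration over $\fc[\zeta]$. The module $\bar N_{\infty}$ which it defines has a finite filtration with graded module $\gr\bar N$. So the support and the cycle of $\bar N_{\infty}$ are the direct images of those of $\gr\bar N$ under the finite radicial morphism
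\begin{equation}\label{Phi}
\Phi\colon\Spec(\bar A^q\ot\fz)[\eta]\longrightarrow\Spec(\bar A^Q\ot\fz)[\zeta].
\end{equation}
For $B=V$, the present definition of $\dim N$ thus agrees with that of~\ref{cycles}.

\subsection{Leading terms}

Fix a finite $R_{m,\Qr}$-module $N$ and a lattice $R_m^r/I$. Let $v$ be the $\pi$-adic valuation on $L^r$. The {\it diagram} of an element $f=\sum f_{\gamma}\zeta^{\gamma}$ of $R_m^r$ is the set of pairs $(v(f_{\gamma}),|\gamma|)\in\Ne^2$ with $f_{\gamma}\neq0$.

For a real number $s$, we define two total orders $s^+$ and $s^-$ on $\Ne^2$. Both begin by comparing the weights $a+sb$ of the pairs $(a,b)$. In case of a tie, the pair with smaller $b$ is the smaller one for $s^+$, and the pair with larger $b$ is the smaller one for $s^-$. The {\it admissible} orders are
$$s^+\quad(0\le s<e)\qquad\text{and}\qquad s^-\quad(0<s\le e).$$
They are well-orders, compatible with addition, and they refine the product order. For each of them,
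\begin{equation}\label{adm}
(0,1)<(e,0).
\end{equation}
If $s>0$, every pair has only finitely many predecessors.

Let $\varpi$ be an indeterminate. The ring $S=\fc[\varpi,\zeta]$ is noetherian, and $P=\bar L^r[\varpi,\zeta]$ is a finite $S$-module. Both are bigraded by the degrees in $\varpi$ and in $\zeta$. Let $\omega$ be admissible and $f\ne0$. We let $\nu_{\omega}(f)=(a,b)$ be the smallest element of the diagram of $f$, and put
$$\lt_{\omega}(f)=\varpi^a\sum_{|\gamma|=b}\overline{\pi^{-a}f_{\gamma}}\;\zeta^{\gamma}\in P .$$
The conditions $\nu_{\omega}(f)\ge\lambda$, for $\lambda\in\Ne^2$, filter $R_m^r$ by subgroups, and the graded group is $P$. Left multiplication by $\pi$, by an element of $A\hot B$, or by $\zeta_i$ shifts this filtration by $(1,0)$, $(0,0)$ or $(0,1)$ respectively. These multiplications induce the $S$-module structure of $P$. Only the case of $\zeta_i$ needs comment. By (\ref{comm}),
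$$\zeta_if_{\gamma}\zeta^{\gamma}-f_{\gamma}\zeta_i\zeta^{\gamma}\in\pi^{v(f_{\gamma})+e}R_m^r\,\zeta^{\gamma},$$
and this error term does not contribute, by (\ref{adm}). Hence the leading terms of the elements of $I$ are the bihomogeneous elements of an $S$-submodule $\lt_{\omega}(I)\subset P$.

\begin{lem}\label{fan}
Let $\omega=s^+$ (resp. $s^-$) be admissible. For every $s'>s$ (resp. $s'<s$) close enough to $s$, and for $\omega'$ either of the two orders attached to $s'$, we have $\lt_{\omega}(I)\subset\lt_{\omega'}(I)$. Equality holds if $s>0$.
\end{lem}
\begin{proof}
Choose $g_1,\dots,g_l\in I$ whose $\omega$-leading terms generate $\lt_{\omega}(I)$. A diagram has finitely many minimal elements for the product order. So, for $s'$ close to $s$, we have $\nu_{\omega'}(g_i)=\nu_{\omega}(g_i)$ for all $i$.

Let $x\in\lt_{\omega}(I)$ be nonzero of bidegree $\lambda$. Write $x=\sum h_i\lt_{\omega}(g_i)$, with $h_i\in S$ bihomogeneous. Lift each $h_i$ to an element $\tilde h_i=\pi^a\sum_{|\gamma|=b}c_{\gamma}\zeta^{\gamma}$ of $R_m$, where $(a,b)$ is its bidegree and $c_{\gamma}\in A\hot B$. Then $g=\sum\tilde h_ig_i$ belongs to $I$, and
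\begin{equation}\label{both}
\nu_{\omega}(g)=\nu_{\omega'}(g)=\lambda,\qquad \lt_{\omega}(g)=\lt_{\omega'}(g)=x .
\end{equation}
This proves the inclusion.

Suppose that $s>0$, and let $f\in I$ be nonzero. Put $\lambda'=\nu_{\omega'}(f)$ and $\lambda=\nu_{\omega}(f)$. If $\lambda\neq\lambda'$, then $\lambda<\lambda'$ for $\omega$, and $\lambda>\lambda'$ for $\omega'$. Take $g$ as in (\ref{both}), with $x=\lt_{\omega}(f)$. Replacing $f$ by $f-g$ preserves $\lt_{\omega'}(f)$ and increases $\nu_{\omega}(f)$. Only finitely many pairs precede $\lambda'$ for $\omega$. So after finitely many steps $\lambda=\lambda'$, and then $\lt_{\omega'}(f)=\lt_{\omega}(f)\in\lt_{\omega}(I)$.
\end{proof}

\subsection{Comparison of two consecutive levels}

Put $N'=R_{m+1,\Qr}\ot_{R_{m,\Qr}}N$. The image of $R_{m+1}^r$ is a lattice in $N'$. We give its reduction $\bar N'$ the quotient filtration by the degree in $\eta'$.

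\begin{prop}\label{chain}
There are finite $\fc[\zeta]$-modules $W^0,\dots,W^l$, each with a good filtration, such that:
\begin{enumerate}
\item[(i)] $W^0=\bar N$;
\item[(ii)] $W^{i+1}_{\infty}$ is a quotient of $W^i_0$, for $0\le i<l$;
\item[(iii)] $W^l=W^l_{\infty}=\gr\bar N'$, where $\zeta_i$ acts by $c\,\eta'_i$ for a constant $c\in k^{\times}$.
\end{enumerate}
\end{prop}
\begin{proof}
Identify $P/(\varpi-1)P$ with $\bar L^r[\zeta]$, and let $G(\omega)$ be its quotient by the image of $\lt_{\omega}(I)$. By~\ref{fan}, there is $s_1\in(0,e)$ with $\lt_{0^+}(I)\subset\lt_{s_1^-}(I)$. By the same lemma and the compactness of $[s_1,e]$, there is a subdivision $s_1<\dots<s_l=e$ with $\lt_{s_i^+}(I)=\lt_{s_{i+1}^-}(I)$. Put $s_0=0$. Then $G(s_{i+1}^-)$ is a quotient of $G(s_i^+)$ for $0\le i<l$. It remains to interpret these modules.

As $\zeta$ is central modulo $\pi$, we have $\bar N=\bar L^r[\zeta]/\bar I$, where $\bar I$ is the image of $I$. If $f\in I$ has nonzero reduction, then $\lt_{0^+}(f)$ is the lowest form of $\bar f$. So $G(0^+)$ is a quotient of $W^0_0$, where $W^0=\bar N$.

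Let $0<s<e$. For $f\ne0$, let $w_s(f)$ be the minimum of $a+sb$ on the diagram of $f$. Let $\ini_s(f)\in P$ be the sum of the terms $\varpi^a\,\overline{\pi^{-a}f_{\gamma}}\,\zeta^{\gamma}$, where $a=v(f_{\gamma})$, for which $a+s|\gamma|=w_s(f)$. Since $s<e$, it follows as above from (\ref{comm}) that the $\ini_s(f)$, for $f\in I$, are the elements homogeneous for the weight of an $S$-submodule of $P$. Let $J_s$ be the image of this submodule in $\bar L^r[\zeta]$. The highest and lowest parts of $\ini_s(f)$, for the degree in $\zeta$, are $\lt_{s^-}(f)$ and $\lt_{s^+}(f)$ respectively. After multiplying by powers of $\varpi$, one writes any element of $J_s$ as a sum of images of forms $\ini_s(f)$ whose weights are distinct modulo $\Ze$. These summands have no degree in $\zeta$ in common. So the highest and lowest forms of the elements of $J_s$ span the images of $\lt_{s^-}(I)$ and $\lt_{s^+}(I)$. For $0<i<l$, the module $W^i=\bar L^r[\zeta]/J_{s_i}$ therefore satisfies
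$$W^i_{\infty}=G(s_i^-),\qquad W^i_0=G(s_i^+).$$

Finally, $\zeta_i=pu\,\eta'_i$ shows that the $\pi$-adic valuation of $R_{m+1}^r$ restricts to $w_e$ on $R_m^r$. We have $N'=R^r_{m+1,\Qr}/I'$ with $I'=R_{m+1,\Qr}I$, and $I_{\Qr}$ is dense in $I'$. So the nonzero elements of the image of $I'\cap R_{m+1}^r$ in $\bar R^r_{m+1}$ are the reductions of the elements $\pi^{-w_e(f)}f$, for $f\in I$. The symbol of such a reduction is obtained from $\lt_{e^-}(f)$ by putting $\varpi=1$ and $\zeta=c\eta'$, where $c$ is the class of $pu/\pi^e$. Hence $G(e^-)=\gr\bar N'$, and we take this module as $W^l$.
\end{proof}

Let $z\in\Spec\fz$, with residue field $\kappa$. Assume that $z$ is a generic point of $\Sigma(N)$ or lies outside $\Sigma(N)$. The localization $(\gr\bar N)_z$ is killed by a power of the maximal ideal of $\fz_z$. Its support is thus a closed subset of $\Spec(\bar A^q\ot\kappa)[\eta]$, whose dimension we call $d_z(N)$. For $d\ge d_z(N)$, put
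$$Z_{z,d}(N)=q^{-n}\,[(\gr\bar N)_z]_d .$$
This effective conical cycle has {\it integer} coefficients, because the matrix ring $\Lambda_m$ acts on $\gr\bar N$.

Fix generators $x_1,\dots,x_h$ of the $k$-algebra $\bar A$. Since $k$ is perfect, the $x_i^q$ generate $\bar A^q$. We use these generators to define $\mu$ and $\preceq$ at each level. Over $\kappa$, the morphism $\Phi$ of (\ref{Phi}) then raises all coordinates to the $p$-th power. We identify its target with $\Spec(\bar A^Q\ot\kappa)[\eta']$ by $\zeta=c\eta'$; the value of $c$ has no effect on conical cycles.

\begin{thm}\label{mono}
We have $\dim N'\le\dim N$ and $\Sigma(N')\subset\Sigma(N)$. For $z$ as above, $d_z(N')\le d_z(N)$, and for $d\geq d_z(N)$,
$$p^n\,Z_{z,d}(N')\preceq\Phi_*Z_{z,d}(N),\qquad p^{n-d}\,\mu(Z_{z,d}(N'))\le\mu(Z_{z,d}(N)).$$
In particular, if $B=V$ and $\dim N\le n$, then $\CC^{(m+1)}(N')\preceq\CC^{(m)}(N)$.
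\end{thm}
\begin{proof}
By~\ref{chain} and~\ref{degen}, the dimension of $W^i$ does not increase with $i$, and an element of $\fz$ which is nilpotent on $W^0$ is nilpotent on every $W^i$. This gives the first two assertions.

Now localize at $z$. This commutes with $W\mapsto W_0$ and $W\mapsto W_\infty$, and all the modules become successive extensions of $(\bar A^Q\ot\kappa)[\zeta]$-modules. Their dimensions again do not increase. By~\ref{cone}, the localized modules satisfy
$$[W^{i+1}_{\infty}]_d\preceq[W^i_0]_d\preceq[W^i_{\infty}]_d .$$
Moreover $[W^0_{\infty}]_d=q^n\Phi_*Z_{z,d}(N)$ by~\ref{coeff}, and $[W^l_{\infty}]_d=Q^nZ_{z,d}(N')$. This gives the first inequality, and the second follows from (\ref{frobdeg}).

If $B=V$, identify the source and target of $\Phi$ with $T^*X$ as in~\ref{cycles}. These identifications preserve $\mu$, and $Z_{z,n}$ becomes the characteristic cycle by (\ref{morita}). The morphism $\Phi$ becomes the absolute Frobenius of $T^*X$, up to a homothety, so it multiplies conical $n$-cycles by $p^n$.
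\end{proof}

\section{Characteristic cycles of holonomic modules}\label{s-hol}

\subsection{Bernstein's inequality with coefficients}

We keep the setting of~\ref{coeff}, and put $N_j=R_{j,\Qr}\ot N$ for $j\ge m$. The algebra $B$ does not change with $j$.

\begin{thm}\label{bernstein}
Let $\delta$ be an integer such that $\dim N\le n+\delta$. Then $\dim\Sigma(N_j)\le\delta$ for all large $j$.
\end{thm}
\begin{proof}
By~\ref{mono}, $\dim N_j\le n+\delta$ for all $j$, and the closed sets $\Sigma(N_j)$ decrease. So they are eventually equal to some $\Sigma$. Suppose that $\Sigma$ has a generic point $z$ whose closure has dimension $>\delta$. For large $j$ we then have $0\le d_z(N_j)\le n-1$. These integers do not increase, so they are eventually equal to some $d\le n-1$. The vectors $\mu^j=\mu(Z_{z,d}(N_j))\in\Ne^{n+1}$ are nonzero, and $p^{n-d}\mu^{j+1}\le\mu^j$. They therefore form an infinite strictly decreasing sequence, which is impossible.
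\end{proof}

Taking $B=V$ and $\delta=-1$ on a finite covering by charts, we recover Bernstein's inequality in the following form, for any $\XX$.

\begin{cor}\label{dies}
Let $\NN$ be a coherent $\Dc{m}_{\XX,\Qr}$-module with $\dim\NN<n$. Then $\NN_j=0$ for all large $j$.
\end{cor}

\subsection{Stability and finite length}

\begin{thm}\label{stability}
Let $\MM$ be a holonomic $\Ddag_{\XX,\Qr}$-module, and $\NN$ a model of $\MM$.
\begin{enumerate}
\item[(i)] For large $m$ we have $\dim\NN_m\le n$, and $\CC^{(m)}(\NN_m)$ is independent of $m$ and of $\NN$. We denote this cycle by $\CC(\MM)$.
\item[(ii)] Holonomic modules are stable under coherent subquotients and extensions, and $\CC$ is additive in exact sequences.
\item[(iii)] If $\CC(\MM)=0$, then $\MM=0$.
\item[(iv)] If $\MM$ has a Frobenius structure, then $\CC(\MM)$ is Berthelot's characteristic cycle.
\end{enumerate}
\end{thm}
\begin{proof}
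Two models become isomorphic at large levels, so we may assume $\dim\NN\le n$. Cover $\XX$ by finitely many charts. By~\ref{mono}, $\dim\NN_m\le n$ for all $m$, and on each chart the cycles $\CC^{(m)}(\NN_m)$ decrease for $\preceq$. They are therefore eventually constant, which proves (i). Exact sequences descend to all large levels, and (ii) follows. Assertion (iii) is~\ref{dies}.

Suppose that $\MM$ has a structure for the $s$-th power of Frobenius. Berthelot's cycle is $\CC^{(m)}(\NN)$, where $\NN$ is the model of level $m$ given by Frobenius descent \cite[4.5.4]{Be2}, \cite[\S5]{Be3}. This model satisfies $\NN_{m+js}\simeq F^{js*}\NN$ for all $j\geq0$. By the definition in~\ref{cycles}, $\CC^{(m+js)}(\NN_{m+js})=\CC^{(m)}(\NN)$, which proves (iv).
\end{proof}

\begin{cor}\label{length}
A holonomic module $\MM$ has finite length in the category of coherent $\Ddag_{\XX,\Qr}$-modules. Its length is at most the sum of the multiplicities of $\CC(\MM)$.
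\end{cor}

\subsection{Duality and purity}

We denote the support of $\CC(\MM)$ by $\Car(\MM)$. To show that it is the characteristic variety at all large levels, we must exclude components of dimension $<n$.

Work on a chart, with $B=V$ and $R=R_m$. Let $N$ be a finite $R_{\Qr}$-module, and put $E^i(N)=\Ext^i_{R_{\Qr}}(N,R_{\Qr})$. We turn right modules into left modules by transposition, which fixes $A$ and sends $\zeta$ to $\pm\zeta$. In the next lemma, supports and multiplicities are those of the reductions of lattices, taken over the centre $\fc[\zeta]$. This ring is regular of dimension $2n$.

\begin{lem}\label{ext}
\begin{enumerate}
\item[(i)] The support of $E^i(N)$ lies in that of $N$, and has dimension $\le2n-i$. Moreover $E^i(N)=0$ for $i<2n-\dim N$.
\item[(ii)] Let $x$ be a generic point of the support of $N$, of codimension $c$. Then $E^c(N)$ and $N$ have the same multiplicity at $x$. In particular $E^c(N)\neq0$.
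\end{enumerate}
\end{lem}
\begin{proof}
Put $H^i=\Ext^i_R(N^{\circ},R)$, so that $H^i_{\Qr}=E^i(N)$. There are exact sequences
$$0\to H^i/\pi H^i\to\Ext^i_{\bar R}(\bar N,\bar R)\to H^{i+1}[\pi]\to0 .$$
Since $\bar R$ is Azumaya, it is self-dual over its centre, and the middle term is $\Ext^i_{\fc[\zeta]}(\bar N,\fc[\zeta])$. Assertion (i) follows from the corresponding facts for regular commutative rings.

At $x$, the middle term vanishes for $i\ne c$, and for $i=c$ it has the same length as $\bar N_x$. Let $\ell$ denote length at $x$. As in (\ref{torsion}), the multiplicity of $E^i(N)$ is $\ell(H^i/\pi H^i)-\ell(H^i[\pi])\ge0$. The sequence for $i=c-1$ gives $\ell(H^c[\pi])=0$. The sequence for $i=c+1$ gives $\ell(H^{c+1}/\pi H^{c+1})=0$, hence $\ell(H^{c+1}[\pi])=0$. The sequence for $i=c$ now gives (ii).
\end{proof}

\begin{prop}\label{purity}
A coherent $\Ddag_{\XX,\Qr}$-module $\MM$ is holonomic if and only if ${\cal E}xt^i(\MM,\Ddag_{\XX,\Qr})=0$ for $i\ne n$. In that case its dual ${\bf D}\MM$ is holonomic, $\CC({\bf D}\MM)=\CC(\MM)$, and every model $\NN$ satisfies $\Car^{(m)}(\NN_m)=\Car(\MM)$ for large $m$.
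\end{prop}
\begin{proof}
We may work on a chart. By flatness, $E^i$ commutes with raising the level, and $E^i=0$ for $i>2n$ by~\ref{ext}. So the stated vanishing holds if and only if, for large $m$, we have $E^i(N_m)=0$ for all $i\ne n$. If $\MM$ is holonomic, this is true for $i<n$ by~\ref{ext}(i), and for $i>n$ by~\ref{ext}(i) and~\ref{dies}.

Conversely, suppose that it is true. By~\ref{ext}(ii), the support of $\bar N_m$ over the centre has pure dimension $n$, and $E^n(N_m)$ has the same cycle. Pass to cones at infinity, as in~\ref{coeff}. We find that $\Car^{(m)}(N_m)$ has pure dimension $n$, and that $E^n(N_m)$, which is a model of ${\bf D}\MM$, has the same characteristic cycle as $N_m$.
\end{proof}

\subsection{An example of oscillation}

Abe \cite[Introduction]{Ab} conjectures that, for every coherent $\NN$ and all large $m$, the variety $\Car^{(m)}(\NN_m)$ is the support of a certain microlocalization of $\NN$. As he points out, this forces these varieties to stabilize.

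Let $\XX=\GG=\widehat{\bf G}_{\rm m}^3$, with coordinates $t_1,t_2,t_3$. Put $\theta_i=t_i\der_i$ and
$$\Theta=\theta_1^8+p\,\theta_2^4\theta_3^8+p^6\theta_3^{16},\qquad \NN=\Dc{0}_{\XX,\Qr}/\Dc{0}_{\XX,\Qr}\Theta .$$

\begin{prop}\label{counter}
The variety $\Car^{(m)}(\NN_m)$ contains the hypersurface $\xi_2=0$ if and only if $m$ is odd. In particular, Abe's conjecture is false in dimension $3$.
\end{prop}
\begin{proof}
We have $\widehat D^{(m)}=A\hot\widehat D^{(m)}(\GG)$, where the algebra $\widehat D^{(m)}(\GG)$ of invariant operators has as topological basis the products of the elements $t_i^j\der_i^{\langle j\rangle}=\lfloor j/q\rfloor!\binom{\theta_i}{j}$; see \cite[\S4]{HS1}. By Amice's theorem \cite{Am}, these polynomials form an orthonormal basis of the functions which are analytic on each coset of $q\Ze_p^3$ in $\Ze_p^3$. That is,
$$\widehat D^{(m)}(\GG)=\prod_{a\in\{0,\dots,q-1\}^3}V\langle u_1,u_2,u_3\rangle,\qquad \theta_i=a_i+qu_i\ \text{ in the factor }a .$$
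In the factor $a$, let $\Theta_a$ be $\Theta$ divided by the largest possible power of $p$. Then $\NN_m$ has a lattice with reduction $\bigoplus_a\bar A[u]/(\bar\Theta_a)$.

Modulo $p$, the polynomial $\binom{a_i+qu_i}{j}$ is constant for $j<q$, and it equals $u_i$ for $j=q$. So the filtration by the degree in $u$ is good, and $\eta_i$ acts on the graded module by $t_i^{-q}u_i$.

The $p$-adic Gauss valuation of $\theta_i$ in the factor $a$ is $v_i=\min(v_p(a_i),m)$. The reduction of $p^{-v_i}\theta_i$ is $u_i$ if $a_i=0$, and a nonzero constant otherwise. The three terms of $\Theta$ have valuations
$$8v_1,\qquad 1+4v_2+8v_3,\qquad 6+16v_3,$$
which are distinct modulo $4$. Hence $\bar\Theta_a$ is a monomial in $u$, and $\Car^{(m)}(\NN_m)$ is the union of the hypersurfaces $\xi_i=0$ for which $u_i$ divides some $\bar\Theta_a$.

Now $u_2$ divides $\bar\Theta_a$ exactly when $a_2=0$ and the middle term has the smallest valuation. As $v_1\le m$, this requires
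$$1+4m+8v_3<8m\qquad\text{and}\qquad 1+4m+8v_3<6+16v_3,$$
that is, $m=2v_3+1$. Conversely, if $m$ is odd, the conditions are met by $a=(0,0,p^{(m-1)/2})$.
\end{proof}

\section{Direct and inverse images}\label{s-op}

In this section $\YY$ is a second formal scheme, and $n'=\dim Y$. For a bounded complex with holonomic cohomology, $\CC$ denotes the alternating sum of the cycles of the cohomology modules.

\subsection{Proper direct images}

Let $f\colon\XX\to\YY$ be proper. We recall from \cite[\S\S2.4, 3.5, 4.3]{Be3} that $f_+$ is defined at each level and is transitive. It preserves bounded complexes with coherent cohomology, and commutes with derived reduction modulo $\pi$. After inverting $p$, it commutes with raising the level and with the passage to $\Ddag$. On the special fibre it commutes with $F^*$ \cite[3.4.4]{Be2}. Consider the maps
$$T^*X\xleftarrow{\ df\ }X\times_YT^*Y\xrightarrow{\ \rho\ }T^*Y .$$
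For $C\subset T^*X$ closed and conical, put $f_{\circ}C=\rho(df^{-1}C)$. For an $n$-cycle $Z$ supported on $C$, put $f_{\circ}Z=\rho_*df^!Z\in CH_{n'}(f_{\circ}C)$.

\begin{lem}\label{laumon}
Let $\NN$ be a coherent $\Dc{m}_{\XX,\Qr}$-module, and $C=\Car^{(m)}(\NN)$. Then $\Car^{(m)}(\HH^if_+\NN)\subset f_{\circ}C$. If $\dim\NN\le n$ and $\dim\HH^if_+\NN\le n'$ for all $i$, then
$$\sum_i(-1)^i\CC^{(m)}(\HH^if_+\NN)=f_{\circ}\CC^{(m)}(\NN)\quad\text{in }CH_{n'}(f_{\circ}C)_{\Qr}.$$
\end{lem}
\begin{proof}
This is the usual argument \cite{La}. Write $\bar\NN=F^{m*}E_0$. The derived reduction of $f_+\NN^{\circ}$ is $F^{m*}f_+E_0$. At level $0$, the Spencer resolution is available in all characteristics. A good filtration of $E_0$ therefore induces a filtration of $f_+E_0$ with graded complex
$${\cal K}=R\rho_*(\omega_{X/Y}\ot Ldf^*\gr E_0).$$
The cohomology of $\cal K$ is coherent and supported on $f_{\circ}C$. The spectral sequence of the filtration and (\ref{torsion}) give the inclusion, and also the equality $\sum(-1)^i[\HH^if_+\NN]=[{\cal K}]$ in $K_0'(f_{\circ}C)$. Apply the Riemann--Roch transformation \cite[\S\S18.1--18.3]{Fu} and take components of dimension $n'$.
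\end{proof}

The set $f_{\circ}C$ may be too large to give holonomicity. For instance, if $f$ lifts a relative Frobenius and $C$ is the zero section, it is the whole of $T^*Y$. The required bound comes from~\ref{bernstein} instead.

\begin{prop}\label{defect}
Let $\NN$ be a coherent $\Dc{m}_{\XX,\Qr}$-module, and $\varepsilon\ge0$ an integer with $\dim\NN\le n+\varepsilon$. Then $\dim\HH^if_+\NN\le n'+\varepsilon$ for all $i$.
\end{prop}
\begin{proof}
We may assume that $\YY$ is a chart. Put $B=\Gamma(\YY,\Dc{m}_{\YY})$, and let $\fz$ be the centre of $\bar B$. The modules $H^i=\Gamma(\YY,\HH^if_+\NN)$ are finite over $B_{\Qr}$. We must show that the reduction of a lattice in $H^i$ has support of dimension $\le n'+\varepsilon$ over $\fz$.

{\it Step 1: a de Rham complex.} Let $g\colon\XX\to\XX\times\YY$ be the graph of $f$. As $g$ is a closed immersion, $g_+\NN$ is a coherent module in degree $0$. By~\ref{laumon}, its dimension is at most $n+n'+\varepsilon$. Choose a lattice in it. For a chart $\UU=\Spf A\subset\XX$ and $j\ge m$, put
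$$R_j(\UU)=\Gamma(\UU,\Dc{j}_{\XX})\hot B,\qquad N(\UU)=\Gamma(\UU\times\YY,g_+\NN).$$
The ring $R_m(\UU)$ is the ring of operators of level $m$ on $\UU\times\YY$, so $N(\UU)$ is finite over $R_m(\UU)_{\Qr}$. Put $N_j(\UU)=R_j(\UU)_{\Qr}\ot N(\UU)$, and let $N_j^{\circ}(\UU)$ be the lattice generated by the chosen one. These constructions are functorial in $\UU$.

For a left $R_j(\UU)$-module $M$, let $\DR(M)=\Omega^{\bullet}_{\XX}(\UU)\ot_AM$ be its de Rham complex along $\XX$. In coordinates it is the Koszul complex of $\der_1,\dots,\der_n$, and its differential is $B$-linear. At level $j$, the product $\der_i\der_i^{\langle l\rangle}$ is a multiple of $\der_i^{\langle l+1\rangle}$ by a constant of $p$-adic valuation at most $j$. Write the elements of $R_j(\UU)$ with their coefficients on the right. We then see that $\der_1,\dots,\der_n$ is a regular sequence for left multiplication on $R_j(\UU)_{\Qr}$, with quotient $(A\hot B)_{\Qr}$. Hence
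\begin{equation}\label{spencer}
\DR(R_j(\UU)_{\Qr})[n]\ \text{ is a free resolution of }\ (\Omega^n_{\XX}(\UU)\hot B)_{\Qr},\ \text{ for every }j\geq m.
\end{equation}
For $j=m$, this is the Spencer resolution of the transfer module of the projection $\XX\times\YY\to\YY$. Fix a finite covering of $\XX$ by charts, and let $C_j^{\bullet}$ be the total \v Cech complex of the complexes $\DR(N_j^{\circ}(\UU))[n]$. By transitivity of direct images, $H^i=H^i(C_m^{\bullet})_{\Qr}$.

{\it Step 2: raising the level along $\XX$.} By (\ref{spencer}), the map $\DR(R_m(\UU)_{\Qr})\to\DR(R_j(\UU)_{\Qr})$ is a quasi-isomorphism. By~\ref{flat}, a resolution of $N(\UU)$ by finite free modules extends to a resolution of $N_j(\UU)$. So $\DR(N(\UU))\to\DR(N_j(\UU))$ is a quasi-isomorphism, and
$$H^i=H^i(C_j^{\bullet})_{\Qr}\qquad\text{as $B_{\Qr}$-modules, for every }j\ge m .$$
Apply~\ref{bernstein}, with $\delta=n'+\varepsilon$, to the finitely many modules $N(\UU)$ which occur. We obtain a level $j$ and an ideal $J\subset\fz$, with $\dim\fz/J\le n'+\varepsilon$, such that $J$ kills $C_j^{\bullet}/\pi C_j^{\bullet}$.

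{\it Step 3: a lattice in the cohomology.} The terms of $C_j^{\bullet}$ are $\pi$-adically complete and torsion free. Let $Z\subset C_j^i$ be the module of cocycles, and $H^{\circ}$ its image in $H^i$. Choose $z_1,\dots,z_s\in Z$ whose classes generate $H^i$ over $B_{\Qr}$. The map
$$B_{\Qr}^s\oplus C^{i-1}_{j,\Qr}\longrightarrow Z_{\Qr},\qquad((b_l),x)\longmapsto\sum b_lz_l+dx,$$
is a continuous surjection of $K$-Banach spaces, so it is open. Hence $\pi^aZ\subset\sum Bz_l+dC_j^{i-1}$ for some $a$. As $B$ is noetherian, $H^{\circ}$ is finite over $B$, and so it is a lattice in $H^i$. Finally, $H^{\circ}/\pi H^{\circ}$ is a quotient of $Z/\pi Z$, which embeds in $C_j^i/\pi C_j^i$. It is therefore killed by $J$.
\end{proof}

\begin{thm}\label{direct}
Let $f\colon\XX\to\YY$ be proper, and let $\MM$ be a holonomic $\Ddag_{\XX,\Qr}$-module, with $C=\Car(\MM)$. Then the modules $\HH^if_+\MM$ are holonomic, their characteristic varieties lie in $f_{\circ}C$, and
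$$\CC(f_+\MM)=f_{\circ}\CC(\MM)\quad\text{in }CH_{n'}(f_{\circ}C)_{\Qr}.$$
If $\dim f_{\circ}C\le n'$, this is an equality of cycles.
\end{thm}
\begin{proof}
Let $\NN$ be a model of $\MM$ with $\dim\NN\le n$. Then $\HH^if_+\NN$ is a model of $\HH^if_+\MM$, and its extension to level $m$ is $\HH^if_+\NN_m$. Holonomicity follows from~\ref{defect} with $\varepsilon=0$. The rest is~\ref{laumon}, applied at a level where all the varieties and cycles concerned have stabilized.
\end{proof}

By dévissage, $f_+$ preserves bounded complexes with holonomic cohomology. The case $\YY=\Spf V$ extends Berthelot's index formula \cite[\S5.4]{Be3}.

\begin{cor}
If $\XX$ is proper and $\MM$ is holonomic, then
$$\sum_i(-1)^i\dim_KH^i(\XX,\Omega^{\bullet}_{\XX}\ot\MM)=(-1)^n\,\big(\CC(\MM)\cdot T^*_XX\big),$$
where $T^*_XX$ is the zero section.
\end{cor}

\subsection{Non-characteristic inverse images}

Let $h\colon\YY\to\XX$ be a morphism, and $C\subset T^*X$ a closed conical subset of pure dimension $n$. We call $h$ {\it non-characteristic} for $C$ if $Y\times_XC$ has dimension $\le n'$ and meets the kernel of $dh\colon Y\times_XT^*X\to T^*Y$ only within the zero section. This is the proper transversality of Saito \cite{Sa}. The map $dh$ is then finite on $Y\times_XC$. For an $n$-cycle $Z$ supported on $C$, we let $h^{\circ}Z$ be the direct image under $dh$ of the pull-back of $Z$ to $Y\times_XT^*X$.

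\begin{thm}\label{inverse}
Let $\MM$ be holonomic, and let $h$ be non-characteristic for $\Car(\MM)$. Then $h^!\MM[n-n']$ is a holonomic module placed in degree $0$, and its characteristic cycle is $h^{\circ}\CC(\MM)$.
\end{thm}
\begin{proof}
If $h$ is smooth, the shifted inverse image is exact, preserves coherence, and commutes with raising the level \cite[\S\S3.4, 4.3]{Be3}. Good filtrations pull back, and the theorem follows. Factoring $h$ through its graph, we are reduced to a closed immersion. The question is local, so we assume that $\XX$ is a chart in which $\YY$ is defined by $t_1=\dots=t_c=0$. Then $h^!\MM[c]$ is the Koszul complex of $t_1,\dots,t_c$ acting on $\MM=\varinjlim\NN_m$.

After shrinking $\XX$ around a given point of $Y$, the variety $\Car(\MM)$ meets the span of $dt_1,\dots,dt_c$ only within the zero section. Take $m$ large enough for~\ref{stability} and~\ref{purity} to apply. Then $\gr\bar\NN_m$ is finite over $\bar A[\eta_{c+1},\dots,\eta_n]$. By completeness, $\NN_m^{\circ}$ is coherent over the subsheaf of $\Dc{m}_{\XX}$ consisting of the operators in $\der_{c+1},\dots,\der_n$ only. In this subsheaf $t_1,\dots,t_c$ are central, and the quotient by them is $\Dc{m}_{\YY}$.

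The sequence $t_1,\dots,t_c$ is regular on $\NN_m$. Indeed, let $T$ be the $t_i$-power torsion of $\NN_m/(t_1,\dots,t_{i-1})\NN_m$. By noetherianity, $T$ is killed by some $t_i^b$. It is stable under $\der_i$, so it is killed by $[\der_i,t_i^b]=bt_i^{b-1}$. As $b$ is invertible in $K$, induction gives $T=0$. Hence
$$h^!\MM[c]=\varinjlim_m\NN_m^Y,\qquad \NN_m^Y=\NN_m/(t_1,\dots,t_c)\NN_m,$$
and $\NN_m^Y$ is a coherent $\Dc{m}_{\YY,\Qr}$-module.

Write $\bar\NN_m=F^{m*}E_0$. The derived reduction of the Koszul complex of $\NN_m^{\circ}$ is $F^{m*}Lh^*E_0$. The complex $Lh^*E_0$ is filtered, and its graded complex is the Koszul complex of $\gr E_0$. By (\ref{torsion}) and Serre's formula for intersection multiplicities, $\dim\NN_m^Y\le n'$ and
$$\CC^{(m)}(\NN_m^Y)=h^{\circ}\CC(\MM).$$

It remains to compare the levels. For $j\ge m$, consider
$$\alpha\colon\Dc{j}_{\YY,\Qr}\ot\NN_m^Y\longrightarrow\NN_j^Y .$$
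On sections, its image is dense, because the image of $\NN_m$ is dense in $\NN_j$. It is also closed, being a submodule of a finite module over a noetherian Banach algebra. So $\alpha$ is surjective. With~\ref{mono}, this gives
$$h^{\circ}\CC(\MM)=\CC^{(j)}(\NN_j^Y)\preceq\CC^{(j)}(\Dc{j}_{\YY,\Qr}\ot\NN_m^Y)\preceq\CC^{(m)}(\NN_m^Y)=h^{\circ}\CC(\MM).$$
All these cycles are therefore equal, and $\ker\alpha$ has dimension $<n'$. By~\ref{dies}, $\alpha$ becomes an isomorphism over $\Ddag_{\YY,\Qr}$. Passing to the limit over $j$, we find that $\NN_m^Y$ is a model of $h^!\MM[c]$. The last display then computes the cycle of this module.
\end{proof}

\section{Modules over the distribution algebra}\label{s-dist}

\subsection{A finite length theorem}

Let $G$ be a connected split reductive group over $V$, with completion $\GG$, and put $\mathfrak g={\rm Lie}(G)\ot K$. Let $P$ be the flag scheme of $G$, with completion $\PP$. Let $D^{\dagger}_0$ be the quotient of $D^{\dagger}(\GG)_{\Qr}$ corresponding to the trivial infinitesimal character. By \cite{HS2}, we have $\Gamma(\PP,\Ddag_{\PP,\Qr})=D_0^{\dagger}$. Moreover $\Gamma(\PP,\cdot)$ is exact on coherent $\Ddag_{\PP,\Qr}$-modules, and is an equivalence onto the finitely presented $D^{\dagger}_0$-modules, with quasi-inverse $\Ddag_{\PP,\Qr}\ot_{D_0^{\dagger}}(\cdot)$.

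\begin{cor}\label{dist}
\begin{enumerate}
\item[(i)] A finitely presented $D_0^{\dagger}$-module with holonomic localization has finite length.
\item[(ii)] Let $M$ be a finitely generated $U(\mathfrak g)$-module with trivial infinitesimal character, such that the algebraic $\DD$-module $\DD_{P_K}\ot_{U(\mathfrak g)}M$ is holonomic. Then $D^{\dagger}(\GG)_{\Qr}\ot_{U(\mathfrak g)}M$ has holonomic localization and finite length.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\MM$ be the localization in (i). By exactness of $\Gamma$, a finitely generated submodule of $\Gamma(\PP,\MM)$ is the module of global sections of the coherent submodule that it generates. By~\ref{length}, chains of finitely generated submodules have bounded length. The same is then true of chains of arbitrary submodules.

For (ii), let $U\subset P$ be an affine open with coordinates, and $\UU$ its completion. Put $D=\Gamma(U_K,\DD_{P_K})$ and $n=\dim P_K$. The holonomic $D$-module $M_U=D\ot_{U(\mathfrak g)}M$ satisfies $\Ext^i_D(M_U,D)=0$ for $i\ne n$. The ring $\Gamma(\UU,\Dc{0}_{\PP})$ is the completion of the noetherian ring $\Gamma(U,\DD^{(0)}_P)$. Hence $\Gamma(\UU,\Ddag_{\PP,\Qr})$ is flat over $D$. The localization restricts on $\UU$ to $\Ddag_{\UU,\Qr}\ot_DM_U$, which therefore satisfies the criterion of~\ref{purity}. We conclude by (i).
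\end{proof}

\vskip4pt
Remark: assertion (ii) applies in particular to all Harish-Chandra modules and all Whittaker modules with trivial infinitesimal character. When $K$ is finite over $\Qr_p$, the algebra $D^{\dagger}(\GG)_{\Qr}$ is the analytic distribution algebra of the wide open congruence group $G^{\circ}$ \cite[\S5.3]{HS1}. Under the anti-equivalence of \cite[\S5.4]{HS1}, the modules in the corollary correspond to admissible analytic representations of finite length.

\end{document}
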